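\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Ge}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\epsilon}

\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[Endpoint estimates on nilpotent groups]
{Endpoint estimates for product kernels\\ and the strong maximal function\\ on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25 (primary), 43A80, 44A12 (secondary).}

\begin{document}

\begin{abstract}
We prove that the strong maximal function on an $n$-dimensional nilpotent Lie group is of weak type $L\log^{n-1}L$, whatever the basis defining the rectangles. We also prove that singular integrals with $k$-parameter product kernels on such a group map $L\log^kL$ locally into $L^1$ and have $L^p$ norms $O((p^2/(p-1))^k)$. All the exponents are sharp. Both results come from an endpoint theorem for multiparameter singular Radon transforms. Its proof combines a weighted Littlewood-Paley inequality with random hashing of scales.
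\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected nilpotent Lie group and $X_1,\dots,X_n$ a basis of its Lie algebra $\Ge$. The strong maximal function
\begin{equation}\label{strong}
{\bf M}f(x)=\sup_{r_1,\dots,r_n>0}\frac1{2^nr_1\cdots r_n}\int_{|t_j|\le r_j}\Big|f\Big(x\exp\sum_jt_jX_j\Big)\Big|\,dt
\end{equation}
was shown to be bounded on $L^p$, $p>1$, by Christ \cite{christ}. His theorem is a basic tool of multiparameter analysis on groups. G{\l}owacki \cite{glowacki} relies on it to prove that the flag kernels of Nagel-Ricci-Stein \cite{nrs} are bounded on $L^p$, a result also obtained by Nagel-Ricci-Stein-Wainger \cite{nrsw}. For the $L^p$ theory of the wider classes of product kernels and multiparameter Radon transforms see Ricci-Stein \cite{rs2} and Stein-Street \cite{ss}.

On $\R^n$ the behaviour of ${\bf M}$ near $L^1$ has been known since Jessen-Marcinkiewicz-Zygmund \cite{jmz}; it is found by composing $n$ one-dimensional operators. On a noncommutative group the translates of a thin rectangle are tilted, and ${\bf M}$ dominates maximal Radon transforms with several parameters. The proofs just quoted deal with such operators by $L^2$ estimates followed by interpolation or a bootstrap in $p$, and the endpoint is lost on the way. In this paper we recover it. We show that the Jessen-Marcinkiewicz-Zygmund inequality
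\begin{equation}\label{jmz}
|\{{\bf M}f>\lambda\}|\le C_n\int_G\frac{|f|}{\lambda}\log^{n-1}\Big(e+\frac{|f|}{\lambda}\Big)
\end{equation}
holds for every $G$ and every basis (Theorem \ref{mainmax}). We also show that if $K$ is a product kernel on the direct sum of any $k$ subspaces of $\Ge$, which need have no relation to the bracket, then
\begin{gather}
\int_G(|f\star K|-\lambda)_+\le C\int_G|f|\log^k\Big(e+\frac{|f|}{\lambda}\Big),\label{modular}\\
\|f\star K\|_p\le C\Big(\frac{p^2}{p-1}\Big)^k\|f\|_p,\qquad 1<p<\infty\label{growth}
\end{gather}
(Theorem \ref{mainker}). The exponents are those of the Euclidean case and cannot be lowered.

The closest earlier results known to us are of two kinds. Endpoint estimates with several parameters are available for Euclidean spaces and for direct products of groups, where no Radon transforms appear; see Bakas-Parissis \cite{bp}, Cowling-Lee-Li-Pipher \cite{cllp} and the references there. For Radon transforms with one parameter on $\R^n$, such as the Hilbert transform along the parabola, Seeger-Tao-Wright \cite{stw} proved the weak type $L\log\log L$. By interpolation this gives $L^p$ norms $O(\frac1{p-1}\log\frac1{p-1})$ as $p\to1$. The case $k=1$ of our Theorem \ref{radon} removes the logarithm. We also mention the recent approach of Sun \cite{sun} to Christ's $L^p$ theorem on the Heisenberg group by covering lemmas.

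Here is the idea of the proof. Let $|f|\le2^N$. At a typical point, all but $O(N)$ values of each dilation parameter are \emph{regular}, in the sense that the averages of $|f|$ grow only very slowly as one passes through that scale. Irregular values are simply counted. At regular values the $L^2$ smoothing of the Radon transform survives the introduction of the weight $(1+\text{average of }|f|)^{-1}$, and we sum by means of a weighted Littlewood-Paley inequality with constant $N^k$. The difficulty with several parameters is that the regular part of $f$, and hence the weight, depends on the scale over which we sum. This dependence is removed in Lemma \ref{hash}, by sorting the points into $2^{O(N)}$ classes according to a random hash of their irregular scales.

The hashing device is borrowed from computer science, where it is known as the Bloom filter \cite{bloom}. The convexity behind the weighted inequality is that of Stein's proof of the $g$-function theorem \cite[Chapter IV]{stein}. Section 3 adapts the method of iterated convolutions of Christ \cite{christ85,christ} and Ricci-Stein \cite{rs1}. The last step, in which a bound for a maximal function improves itself through a square function, is modelled on Nagel-Stein-Wainger \cite{nsw} and Duoandikoetxea-Rubio de Francia \cite{dr}.

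\section{Preliminaries}

All groups and subgroups are connected, simply connected and nilpotent. They are identified with their Lie algebras, so that the identity is $0$ and the Haar measure is the Lebesgue measure. A set \emph{generates} a group if it generates the Lie algebra. For a finite measure $\tau$ we put
\[
f\star\tau(x)=\int f(xy^{-1})\,d\tau(y).
\]
The norm of this operator on $L^2$ is denoted by $\|\tau\|$, the kernel of its adjoint by $\widetilde\tau$, and the total variation by $\|\tau\|_1$. The Dirac mass at $y$ is $\Delta_y$. For $n\in\Z^I$ we write $|n|=\max|n_i|$. An integer $c$ used as an element of $\Z^I$ means $(c,\dots,c)$.

Let $I$ be a finite set. A group $L$ is \emph{$I$-graded} if
\[
L=\bigoplus_\alpha L_\alpha,\qquad[L_\alpha,L_\beta]\subset L_{\alpha+\beta},\qquad\alpha,\beta\in[0,\infty)^I\setminus\{0\}.
\]
The elements of the spaces $L_\alpha$ are the \emph{weight vectors}. For $m\in\R^I$, the automorphism $\delta_m$ multiplies $L_\alpha$ by $2^{\alpha\cdot m}$, and $\tau_m$ denotes the image of a measure $\tau$ under $\delta_m$. Integrable functions are dilated as measures. Let $\pi_i$ be the endomorphism which annihilates the $L_\alpha$ with $\alpha_i>0$ and fixes the others. A measure is \emph{$i$-cancellative} if its image under $\pi_i$ is zero, and \emph{cancellative} if this is so for all $i\in I$. Let $L^i$ be the sum of those $L_\alpha$ for which $\alpha_j=0$ whenever $j\ne i$. We call $L$ \emph{pure} if the subgroups $L^i$ are all nontrivial and together generate $L$.

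Fix a Euclidean norm in which the $L_\alpha$ are orthogonal. Let $\Ball$ be its unit ball and $\phi=|\Ball|^{-1}1_{\Ball}$. Then $\delta_l\Ball\subset\delta_m\Ball$ if $l\le m$ coordinatewise, and every bounded set lies in some $\delta_c\Ball$. Put
\[
\M_Lf=\sup_{m\in\Z^I}|f|\star\phi_m.
\]
In coordinates of the second kind formed from weight vectors, $\M_L$ is dominated by a composition of $\dim L$ one-dimensional maximal operators. Hence
\begin{equation}\label{crude}
\|\M_Lf\|_p^p\le A(p-1)^{-b}\|f\|_p^p,\qquad1<p\le3/2,
\end{equation}
with $b=\dim L$ and some $A\ge1$. Any such estimate remains true for functions on a group containing $L$, by Fubini's theorem.

Let $V=V_1\times\dots\times V_k$, where each $V_i$ is a Euclidean space with a one-parameter group of diagonal dilations with positive exponents. We write $\delta_m$ also for the map which dilates $V_i$ by $2^{m_i}$. Let $G$ be $\{1,\dots,k\}$-graded, and let $\gamma:V\to G$ be a polynomial map whose values generate $G$ and which satisfies $\gamma\circ\delta_m=\delta_m\circ\gamma$ for all $m\in\R^k$. For a nonempty $I\subset\{1,\dots,k\}$ with complement $B$, write the points of $V$ as $(t,z)$, where $t\in\prod_{i\in B}V_i$ and $z\in\prod_{i\in I}V_i$. Put
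\[
\gamma_I(t,z)=\gamma(t,z)\gamma(t,0)^{-1},
\]
and let $L_I$ be the group generated by the values of $\gamma_I$. It is invariant under all $\delta_m$ and annihilated by $\prod_{i\in I}\pi_i$. So it is $I$-graded by the dilations $\delta_m$ with $m_B=0$. We call $\gamma$ \emph{admissible} if all the groups $L_I$ are pure.

\begin{proposition}\label{examples}
The following maps are admissible.

i) Every nonzero $\gamma$ as above with $k=1$.

ii) The map $(t_1,\dots,t_k)\mapsto\exp(t_1+\dots+t_k)$ into a free nilpotent group generated by $V$, where all $V_i\ne0$.

iii) The map $\exp(t_1Y_1)\cdots\exp(t_qY_q)$, where $G$ is pure and $Y_1,\dots,Y_q$ are nonzero weight vectors in $\bigcup_iG^i$ which generate $G$. Here $V_i$ consists of the variables $t_\nu$ with $Y_\nu\in G^i$.
\end{proposition}

\begin{proof}
Part i) is obvious. In ii), the curve $g(a)=\exp(a(t+z))\exp(-at)$ satisfies $g^{-1}g'=e^{a\operatorname{ad}t}z$. So $\gamma_I(t,z)=g(1)$ lies in the group generated by the vectors $(\operatorname{ad}t)^jz_i$, $i\in I$. The part of $\gamma_I(t,z)$ linear in $z$ is $\sum_j(\operatorname{ad}t)^jz/(j+1)!$. By separating homogeneous terms we see that $(\operatorname{ad}t)^jz_i\in L_I$, and then clearly $(\operatorname{ad}t)^jz_i\in(L_I)^i$.

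In iii), $\gamma_I$ is the product of the elements $g_\nu\exp(t_\nu Y_\nu)g_\nu^{-1}$ with $Y_\nu\in G^i$, $i\in I$, where $g_\nu$ is the product of the preceding factors with indices in $B$. Each of these elements is itself a value of $\gamma_I$ and belongs to $(L_I)^i$.
\end{proof}

In the next three sections $L$ is a pure group graded by $I=\{1,\dots,s\}$, and $G$ is any group containing $L$. Kernels live on $L$, and they act on functions on $G$.

\section{Convolutions of measures}

Let $D=\dim L$. We use the following fact (cf.\ \cite{rs1}). If $\Gamma$ is a polynomial map into $L$, $\Gamma(0)=0$, and the values of $\Gamma$ generate $L$, then
\begin{equation}\label{submersion}
(z_1,\dots,z_D)\mapsto\Gamma(z_1)\cdots\Gamma(z_D)\quad\text{is a submersion at some point.}
\end{equation}
Indeed, after complexification the Zariski closures of the sets of $q$-fold products form an increasing chain of irreducible varieties. The chain is constant from some $q\le D$ on. Its last term is closed under multiplication, so it is an algebraic subgroup, and hence the whole group.

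\begin{lemma}\label{holder}
Let $\Gamma$ range over a compact family of polynomial maps into $L$ of bounded degree, each a submersion somewhere. Let $a$ range over a bounded subset of $C^1_c$. Then the image $\rho$ of $a\,dz$ under $\Gamma$ belongs to $L^r$ for some $r>1$, and
\[
\|\rho\star(\Delta_y-\Delta_{y'})\|_1\le C|y-y'|^\e
\]
for $y,y'$ in a bounded set, with $C$ and $\e>0$ independent of $\Gamma$ and $a$.
\end{lemma}

\begin{proof}
By compactness, some $D\times D$ minor $\mathcal J$ of $\Gamma'$ has a coefficient bounded away from zero. So $\{|\mathcal J|<2\lambda\}$ meets the support of $a$ in measure at most $C\lambda^c$, for $0<\lambda\le1$. Split $a$ by a smooth cutoff in $\mathcal J/\lambda$. Where $|\mathcal J|\ge\lambda$, lift the coordinate vector fields by Cramer's rule and integrate by parts. This gives $\rho=\rho'_\lambda+\rho''_\lambda$ with $\|\rho'_\lambda\|_1\le C\lambda^c$ and $\|\nabla\rho''_\lambda\|_1\le C\lambda^{-2}$. Optimizing in $\lambda$ we get the inequality. By the Sobolev embedding and H\"older's inequality, $\sum_j(\rho''_{2^{-j-1}}-\rho''_{2^{-j}})$ converges in $L^r$ for $r$ close to $1$.
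\end{proof}

\begin{corollary}\label{word}
There is a sequence $Y_1,\dots,Y_q$ of nonzero weight vectors in $\bigcup_iL^i$, generating $L$, such that the convolution of the uniform probability measures on the segments $[-1,1]Y_\nu$ has a bounded density which is bounded below near $0$.
\end{corollary}

\begin{proof}
Repeat a generating sequence $D$ times. By \eqref{submersion} and Lemma \ref{holder} the density is in $L^r$, $r>1$. By Young's inequality, further repetitions give a bounded density $\rho$. Appending the reversed sequence we obtain $\rho\star\widetilde\rho$, which is continuous and positive at $0$.
\end{proof}

A \emph{polynomial measure} is the image of $a\,dz$, $a\in C_c^1$, under a polynomial map $\Gamma$ into $L$ with $\Gamma(0)=0$. We call it \emph{$i$-full} if the span of $[L,L]$ and the values of $\Gamma$ contains $L^i$, and \emph{full} if this is so for every $i$. Functions in $C_c^1(L)$ are full, and functions in $C_c^1(L^i)$ are $i$-full.

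\begin{lemma}\label{ortho}
Let $\tau^1,\dots,\tau^q$ be polynomial measures, given by $\Gamma_j$ and $a_j$, and let $l^1,\dots,l^q\in\Z^I$. Suppose that for each $i$ the maximum $M_i=\max_jl^j_i$ is attained at an index $j$ for which $\tau^j$ is $i$-full. If $\tau^h$ is $i$-cancellative, then
\[
\|\tau^1_{l^1}\star\dots\star\tau^q_{l^q}\|\le C2^{-\e(M_i-l_i^h)}\prod_j\|a_j\|_{C^1},
\]
where $C$ and $\e>0$ depend only on the $\Gamma_j$ and on a ball containing the supports of the $a_j$.
\end{lemma}

\begin{proof}
We may assume that $\|a_j\|_{C^1}=1$ and, after a dilation, that all $M_i=0$. The convolution, call it $\tau$, is a polynomial measure given by $\Gamma=\prod_j\delta_{l^j}\Gamma_j(z_j)$. The endomorphisms $\delta_l$ extend continuously to $l\in[-\infty,0]^I$. Thus $\Gamma$ belongs to a compact family, indexed by those $(l^j)$ for which, for each $i$, some $i$-full factor has $l^j_i=0$. The values of each member of the family span $L$ modulo $[L,L]$, so they generate $L$. By \eqref{submersion}, Lemma \ref{holder} applies uniformly to $\rho=(\tau\star\widetilde\tau)^{\star D}$. Its inequality passes to $\rho\star\tau^1_{l^1}\star\dots\star\tau^{h-1}_{l^{h-1}}$. Now
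\[
\tau^h_{l^h}=\int(\Delta_y-\Delta_{\pi_iy})\,d\tau^h_{l^h}(y),
\]
and $|y-\pi_iy|\le C2^{cl_i^h}$ on the support, with $c>0$. Therefore
\[
\|\tau\|^{2D+2}\le\|\rho\star\tau\star\widetilde\tau\|_1\le C2^{c\e l_i^h}.\qedhere
\]
\end{proof}

In particular, if $\tau$ and $\tau'$ are full and cancellative, then
\begin{equation}\label{two}
\|\tau_l\star\tau'_m\|\le C2^{-\e|l-m|}.
\end{equation}

\section{Littlewood-Paley theory}

For a positive function $u$ let
\[
\E(v,u)=\int\frac{|v|^2}u.
\]
This is convex in $v$ and decreasing in $u$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{jensen}
\E\Big(\sum v_j,\sum u_j\Big)\le\sum\E(v_j,u_j),\qquad\E(v\star\tau,u\star|\tau|)\le\|\tau\|_1\,\E(v,u).
\end{equation}
The letter $N$ will always denote an integer not less than $2$. An \emph{$N$-weight} is a positive function $u$ with $\sup u\le2^N\inf u$. For an interval $Q$ we denote by $Q_\pm$ its halves, by $u(Q)$ the integral of $u$ over $Q$, and by $\langle u\rangle_Q$ the mean.

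\begin{lemma}\label{line}
Let $u$ be an $N$-weight on $\R$ and $v\in L^2(\R)$. For every dyadic grid,
\begin{equation}\label{dyadic}
\sum_Q\frac{|v(Q_+)-v(Q_-)|^2}{u(Q)}\le8N\E(v,u).
\end{equation}
If $\omega\in C^1_c(\R)$ has mean zero, there is a compactly supported probability measure $\lambda$ such that
\begin{equation}\label{smoothline}
\sum_{c\in\Z}\E(v\star\omega_{(c)},u\star\lambda_{(c)})\le CN\E(v,u).
\end{equation}
Here the subscript denotes dilation by $r2^{\alpha c}$, where $r,\alpha>0$, and $C$ depends only on $\omega$ and $\alpha$.
\end{lemma}

\begin{proof}
Assume that $v$ is real and $1\le u\le2^N$. Let $\theta=1-1/N$ and $F(v,u)=v^2u^{-\theta}$. The Hessian form of $F$ is at least
\[
2\frac{1-\theta}{1+\theta}\,u^{-\theta}dv^2\ge\frac{dv^2}{Nu}.
\]
Write $d_Q=v(Q_+)-v(Q_-)$ and $F_Q=|Q|F(\langle v\rangle_Q,\langle u\rangle_Q)$. Since $\langle u\rangle_{Q_\pm}\le2\langle u\rangle_Q$, we get
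\[
F_{Q_+}+F_{Q_-}-F_Q\ge\frac{d_Q^2}{4Nu(Q)}.
\]
The left-hand sides telescope to at most $\int F(v,u)\le2\E(v,u)$, which proves \eqref{dyadic}.

There are finitely many dyadic grids such that every interval is contained in a member of one of them of comparable length. Choose such a $Q$ for the support of $\omega_{(c)}(x-\cdot)$, and expand this function in the Haar series on $Q$. With $Q'$ running over the $j$-th generation of subintervals of $Q$,
\[
|v\star\omega_{(c)}(x)|^2\le\Big(\frac C{|Q|}\sum_{j\ge0}2^{-j}\sum_{Q'}|d_{Q'}|\Big)^2\le\frac{C\langle u\rangle_Q}{|Q|}\sum_{j\ge0}2^{-j}\sum_{Q'}\frac{d_{Q'}^2}{u(Q')}.
\]
If $\lambda$ is uniform on a large interval, then $\langle u\rangle_Q\le Cu\star\lambda_{(c)}(x)$. A given $Q$ serves boundedly many $c$ and a set of $x$ of measure $O(|Q|)$. So \eqref{smoothline} follows from \eqref{dyadic}.
\end{proof}

\begin{proposition}\label{paley}
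There are finitely many pairs $(\Psi,\Theta)$ of cancellative functions in $C_c^\infty(L)$ such that
\begin{equation}\label{unity}
f=\sum_{(\Psi,\Theta)}\sum_{l\in\Z^I}f\star\Psi_l\star\Theta_l,\qquad f\in L^2(G),
\end{equation}
and, for every $N$-weight $u$ on $G$ and $v\in L^2(G)$,
\begin{equation}\label{weighted}
\sum_{l\in\Z^I}\E(v\star\Psi_l,u\star\phi_l)\le CN^s\E(v,u).
\end{equation}
\end{proposition}

\begin{proof}
Let $S_i$ be the sum of the $L_\alpha$ with $\alpha_i>0$ and $\alpha_j=0$ for $j>i$. Then $L$ is an iterated semidirect product of the groups $S_1,\dots,S_s$. We first work on $S=S_i$. A prime will denote dilation by $2$ in the $i$-th parameter.

A test function $g$ on $S$ of mean zero is a divergence. Hence it can be written both as $\sum_YY\star g_Y$ and as $\sum_Yg^Y\star Y$, where $g_Y,g^Y$ are test functions and $Y$ runs over a basis of weight vectors, regarded as distributions supported at $0$. By the theorem of Dixmier-Malliavin \cite{dm}, every test function on a Lie group is a finite sum of convolutions of two test functions.

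Take $\varphi\in C_c^\infty(S)$ of integral $1$, and let $a=\Delta_0-\varphi$ and $\zeta=\Delta_0-a\star a$. Then $\zeta$ is a test function of integral $1$, and
\[
\zeta-\zeta'=a'\star(\varphi-\varphi')+(\varphi-\varphi')\star a.
\]
By the preceding remarks this is a finite sum of terms $\Psi^i\star\Theta^i$, where $\Psi^i,\Theta^i\in C_c^\infty(S)$ both have mean zero. The sum of $(\zeta-\zeta')_l$ over $l_i$ telescopes, and converges strongly to the identity on $L^2(G)$. Put
\[
\Psi=\Psi^1\star\dots\star\Psi^s,\qquad\Theta=\Theta^s\star\dots\star\Theta^1.
\]
These are test functions on $L$, and they are cancellative because $\pi_i$ annihilates $S_i$. By \eqref{two} and the Cotlar-Stein lemma the series \eqref{unity} converges unconditionally. Since $\Psi^i_l$ and $\Theta^i_l$ depend only on $l_1,\dots,l_i$, we obtain \eqref{unity} by summing over $l_s$, then over $l_{s-1}$, and so on.

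On the line, $\Delta_0=a_0+\partial^4a_1$ with $a_0,a_1\in C_c^2$. Applying this to $\Psi^i=\sum Y\star g_Y$, we write $\Psi^i$ as a finite sum of terms $\omega\star g$. Here $g\in C_c^\infty(S_i)$, and $\omega$ is a $C_c^1$ function of mean zero on a line $\R Y$, where $Y$ has a weight $\alpha$ with $\alpha_i>0$. Use \eqref{smoothline} on the cosets of these lines, and then \eqref{jensen}. We find a bounded, compactly supported probability density $\lambda^i$ on $S_i$ such that
\[
\sum_{l_i}\E(v\star\Psi^i_l,u\star\lambda^i_l)\le CN\E(v,u),
\]
uniformly in $l_1,\dots,l_{i-1}$. An average of translates of $u$ is again an $N$-weight, so we can apply this for $i=s,\dots,1$ in turn. As $\lambda^1\star\dots\star\lambda^s\le C\phi_c$ for some integer $c$, we get \eqref{weighted} after replacing $\Psi,\Theta$ by $\Psi_{-c},\Theta_{-c}$.
\end{proof}

The finite sum over the pairs $(\Psi,\Theta)$ will be suppressed from now on. For a family $F=(F_m)_{m\in\Z^I}$ in $L^2(G)$ with finitely many nonzero terms, let
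\[
F^*=\sup_R\Big|\sum_{m\in R}F_m\Big|,\qquad\N_L(F)^2=\sum_{m,n\in\Z^I}(1+|n|)^{s+1}\|F_m\star\Psi_{m+n}\|_2^2.
\]
The supremum is taken over all \emph{boxes} $R$, that is, products of finite intervals of integers.

\begin{proposition}\label{partial}
We have $\|F^*\|_2\le C\N_L(F)$.
\end{proposition}

\begin{proof}
By \eqref{unity}, $F_m=\sum_nF_m\star\Psi_{m+n}\star\Theta_{m+n}$. A sum over a box is a combination of $2^s$ sums over orthants. Hence it is enough to show that
\begin{equation}\label{orthant}
\Big\|\sup_m\Big|\sum_{l\ge m}h_l\star\Theta_l\Big|\Big\|_2^2\le C\sum_l\|h_l\|_2^2.
\end{equation}
Take $\zeta^i\in C_c^\infty(L^i)$ of integral $1$. Its dilates depend on one integer $c$, and we put $\xi^i_c=\zeta^i_c-\zeta^i_{c+1}$. Let
\[
\beta^i=1_{\{l_i\ge m_i\}}\Delta_0-\zeta^i_{m_i}=\sum_{n_i\in\Z}\big(1_{\{l_i\ge m_i\}}-1_{\{l_i+n_i\ge m_i\}}\big)\xi^i_{l_i+n_i}.
\]
The coefficient vanishes unless $|m_i-l_i|\le|n_i|$. We have
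\[
1_{\{l\ge m\}}\Delta_0=\sum_{E\subset I}\ \prod_{i\in E}\beta^i\star\prod_{i\notin E}\zeta^i_{m_i},
\]
where the first convolution product is in the increasing and the second in the decreasing order. To see this, note that the factor with the largest index stands in the middle, where the two choices add up to a scalar, and use induction.

The factors $\zeta^i_{m_i}$ are controlled by the Hardy-Littlewood maximal operators of the homogeneous groups $L^i$. For $n\in\Z^E$, let $\Theta^n=\Theta\star\prod_{i\in E}\xi^i_{n_i}$. Replacing the supremum over $m_E$ by a square sum, we bound the norm in \eqref{orthant} by
\[
C\sum_E\sum_{n\in\Z^E}(1+|n|)^s\Big(\sum_{a\in\Z^E}\Big\|\sum_{l_E=a}h_l\star\Theta^n_l\Big\|_2^2\Big)^{1/2}.
\]
Lemma \ref{ortho} gives $\|\Theta^n\|\le C2^{-\e|n|}$: use the cancellation of $\Theta$ if $n_i>0$, and that of $\xi^i_{n_i}$ if $n_i<0$. With the cancellation of $\Theta$ or $\widetilde\Theta$ it also gives $\|\Theta^n_l\star\widetilde{\Theta^n_{l'}}\|\le C2^{-\e|l-l'|}$, uniformly in $n$. So the last norm is at most $C2^{-\e(|n|+|l-l'|)/2}$, and \eqref{orthant} follows on expanding the squares.
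\end{proof}

\section{Regular scales}

Given measurable sets $E_{i,c}\subset G$, where $i\in I$ and $c\in\Z$, we write
\[
A_i(x)=\{c:x\in E_{i,c}\},\qquad\chi_m=\prod_{i\in I}(1-1_{E_{i,m_i}}).
\]
We think of $A_i(x)$ as the set of irregular values of the $i$-th parameter at $x$.

\begin{lemma}\label{regular}
Let $\eta>0$. Let $u\in L^1(G)$ and $0\le u\le2^N$. There are sets $E_{i,c}$ such that
\begin{equation}\label{few}
\sum_{i,c}\int_{E_{i,c}}u\le C_\eta N\int u
\end{equation}
and, for all $m,n\in\Z^I$,
\begin{equation}\label{slow}
(u\chi_m)\star\phi_{m+n}\le C_\eta2^{\eta|n|}(1+u\star\phi_{m+|n|+c_0}).
\end{equation}
The integer $c_0$ depends only on $L$.
\end{lemma}

\begin{proof}
It suffices to obtain \eqref{slow} with $2^{C\eta|n|}$, where $C$ depends only on $L$. Let $Y_1,\dots,Y_q$ be as in Corollary \ref{word}. By means of a cross-section we parametrize each coset $x\exp(\R Y_\nu)$ by $\R$. Its dyadic intervals will be called $\nu$-intervals. Let $w=1+u$ and
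\[
\kappa_{\nu,j}(x)=|u(Q_+)-u(Q_-)|^2/w(Q)^2,
\]
where $Q$ is the $\nu$-interval of length $2^j$ containing $x$. By \eqref{dyadic},
\[
\int u\sum_j\kappa_{\nu,j}\le CN\E(u,w)\le CN\int u.
\]
Let $Y_\nu\in L^i$, so that $\delta_mY_\nu=2^{\alpha m_i}Y_\nu$ with $\alpha>0$. Say that $c$ is $\nu$-irregular at $x$ if
\[
\sum_{|j-\alpha c|\le d}\kappa_{\nu,j}(x)>\eta^2d\quad\text{for some integer }d\ge1.
\]
By the Vitali covering lemma, the number of such $c$ is at most $C\eta^{-2}\sum_j\kappa_{\nu,j}(x)$. In passing from an interval to one of its halves, the mean of $w$ grows at most by the factor $1+\sqrt\kappa\le e^{\eta+\kappa/\eta}$. So if $c$ is not $\nu$-irregular at $x$, then
\begin{equation}\label{means}
\langle w\rangle_{Q'}\le e^{4\eta d}\langle w\rangle_Q
\end{equation}
for all $\nu$-intervals $x\in Q'\subset Q$ with lengths between $2^{\alpha c-d}$ and $2^{\alpha c+d}$.

Let $E^0_{i,c}$ be the set of points at which $c$ is $\nu$-irregular for some $\nu$ with $Y_\nu\in L^i$. For $\nu=1,\dots,q$, let $E^\nu_{i,c}$ be the union of $E^{\nu-1}_{i,c}$ and all the $\nu$-intervals $Q$ with
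\[
u(Q\cap E^{\nu-1}_{i,c})>u(Q)/(2s).
\]
Each step multiplies the integral of $u$ over the set by at most $1+2s$. Thus the sets $E_{i,c}=E^q_{i,c}$ satisfy \eqref{few}.

Fix $m$ and $n$, and let $J=|n|$. Let $u_\nu$ be the restriction of $u$ to the complement of $\bigcup_iE^\nu_{i,m_i}$, so that $u_q=u\chi_m$. Choose $r=2^{-C(J+1)}\le1/8$ with $r\Ball\subset\delta_{-2J}\Ball$. Let $\lambda^\flat_\nu$, $\lambda^\sharp_\nu$ and $\beta_a$ be the images under $\delta_{m+J}$ of the uniform probability measures on $[-r,r]Y_\nu$, $[-1,1]Y_\nu$ and $ar\Ball$, respectively. We claim that
\begin{equation}\label{onestep}
u_\nu\star\lambda^\flat_\nu\le\Lambda(1+u_{\nu-1}\star\lambda^\sharp_\nu),\qquad\Lambda=C_\eta2^{C\eta J}.
\end{equation}
Indeed, measure lengths in the unit $2^{\alpha(m_i+J)}$, where $i$ and $\alpha$ belong to $Y_\nu$. The interval of radius $r$ about a given point meets at most three $\nu$-intervals $Q'$ with length in $(r,2r]$. Their ancestors $Q$ with length in $(1/4,1/2]$ lie within distance $1$ of the point. If $u_\nu$ does not vanish on $Q'$, then $Q'$ contains a point outside all the sets $E^\nu_{j,m_j}$. Then \eqref{means} holds with some $d\le C(J+1)$, and moreover $u(Q)\le2u_{\nu-1}(Q)$. This proves \eqref{onestep}.

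For each $a\ge1$ there are $a'$ and $a''$, independent of $r\le1$, such that
\[
\beta_a\le C\lambda^\flat_\nu\star\beta_{a'},\qquad\lambda^\sharp_\nu\star\beta_{a'}\le C\beta_{a''}\star\lambda^\sharp_\nu.
\]
To check this, undo the dilation $\delta_{m+J}$. The first inequality holds because a product of two elements of Euclidean norm $O(r)$ has norm $O(r)$. The second holds because conjugation by a bounded element is a bounded linear map. Together with \eqref{onestep} they give
\[
u_\nu\star\beta_a\le C\Lambda(1+u_{\nu-1}\star\beta_{a''}\star\lambda_\nu^\sharp).
\]
We use this for $\nu=q,\dots,1$ and apply Corollary \ref{word}. With some fixed $a$ and $c$,
\[
u_q\star\beta_1\le C\Lambda^q(1+u\star\beta_a\star\lambda_1^\sharp\star\dots\star\lambda_q^\sharp)\le C\Lambda^q(1+u\star\phi_{m+J+c}).
\]
Finally, $\beta_1$ is supported in $\delta_{m+n}\Ball$. So, if $c$ and then $c_0$ are large enough,
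\[
\phi_{m+n}\le C\beta_1\star\phi_{m+n+c},\qquad\phi_{m+J+c}\star\phi_{m+n+c}\le C\phi_{m+J+c_0},
\]
and \eqref{slow} follows.
\end{proof}

To make use of \eqref{slow} we need a version of \eqref{weighted} in which both the function and the weight are cut off by $\chi_m$. This is the main point of the argument.

\begin{lemma}\label{hash}
Let $f\in L^1(G)$ and $|f|\le2^N$. Suppose that $\sum_i\#A_i(x)\le C_0N$ whenever $f(x)\ne0$. Then, for every $n\in\Z^I$,
\[
\sum_m\E\big((f\chi_m)\star\Psi_{m+n},\ 1+(|f|\chi_m)\star\phi_{m+n}\big)\le CN^s\|f\|_1,
\]
where $C$ depends only on $L$ and $C_0$.
\end{lemma}

\begin{proof}
Let $h_i(c)$, where $i\in I$ and $c\in\Z$, be independent random variables uniformly distributed in $\{1,\dots,N\}$. Give the point $x$ the \emph{label} $\ell(x)=(h_i(A_i(x)))_{i\in I}$. A label is an $s$-tuple of subsets of $\{1,\dots,N\}$, so there are $2^{sN}$ labels. Write $\ell\sim m$ if $h_i(m_i)\notin\ell_i$ for all $i$. Then $\ell(x)\sim m$ implies $\chi_m(x)=1$. Where $f(x)\ne0$, the probability that $\ell(x)\sim m$ equals
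\[
\chi_m(x)P(x),\qquad P(x)=(1-1/N)^{\sum_i\#A_i(x)}\ge4^{-C_0}.
\]
Note that $P$ does not depend on $m$. Let
\[
v_\ell=\frac fP\,1_{\{\ell(x)=\ell\}},\qquad u_\ell=2^{-sN}+|f|1_{\{\ell(x)=\ell\}},
\]
with $v_\ell=0$ where $f=0$. For every outcome, $u_\ell$ is an $(s+2)N$-weight and
\[
\sum_{\ell\sim m}u_\ell\le1+|f|\chi_m.
\]
Hence, by \eqref{jensen} and \eqref{weighted},
\begin{align*}
\sum_m\E\Big(\sum_{\ell\sim m}v_\ell\star\Psi_{m+n},\ 1+(|f|\chi_m)\star\phi_{m+n}\Big)
&\le\sum_\ell\sum_m\E(v_\ell\star\Psi_{m+n},u_\ell\star\phi_{m+n})\\
&\le CN^s\sum_\ell\E(v_\ell,u_\ell)\le CN^s\|f\|_1.
\end{align*}
The weights on the left are not random, and the expectation of $\sum_{\ell\sim m}v_\ell$ is $f\chi_m$. We take expectations and use the convexity of $\E$ in the first variable.
\end{proof}

\begin{corollary}\label{good}
Let $\eta>0$. Let $f\in L^1(G)$ and $|f|\le2^N$. There are sets $\Omega$ and $E_{i,c}$ such that
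\[
\int_{G\setminus\Omega}|f|\le\frac12\|f\|_1,\qquad\sum_{i,c}1_{E_{i,c}}\le C_\eta N\quad\text{on }\Omega,
\]
and, for every $n\in\Z^I$,
\[
\sum_m\E\big((f1_\Omega\chi_m)\star\Psi_{m+n},\ 1+|f|\star\phi_{m+|n|+c_0}\big)\le C_\eta2^{\eta|n|}N^s\|f\|_1.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{regular} to $u=|f|$, and obtain $\Omega$ from \eqref{few} by Chebyshev's inequality. Then apply Lemma \ref{hash} to $f1_\Omega$ and use \eqref{slow}.
\end{proof}

\section{Singular Radon transforms}

Let $\gamma:V\to G$ be an admissible map with $k$ parameters. Let $\psi^{(m)}$, $m\in\Z^k$, be functions on $V$ with supports in a fixed ball such that
\begin{equation}\label{bumps}
\sup_m\|\psi^{(m)}\|_{C^1}<\infty,\qquad\int_{V_i}\psi^{(m)}(t_1,\dots,t_k)\,dt_i=0,\quad1\le i\le k.
\end{equation}
With a slight abuse of notation, let $\sigma_m$ be the image of $\psi^{(m)}dt$ under $\delta_m\circ\gamma$. We consider the operators
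\[
T^*f=\sup_R\Big|\sum_{m\in R}f\star\sigma_m\Big|,\qquad M_\gamma f(x)=\sup_{m\in\Z^k}\int_{\max|t_i|\le1}|f(x\gamma(\delta_mt)^{-1})|\,dt,
\]
where $R$ runs over the boxes in $\Z^k$. In estimating $T^*$ we may assume that only finitely many $\psi^{(m)}$ are nonzero.

\begin{lemma}\label{dominate}
For a suitable choice of the $\psi^{(m)}$ we have $M_\gamma f\le CT^*|f|$ for all bounded $f$ with compact support.
\end{lemma}

\begin{proof}
Let $\varphi_i\in C_c^\infty(V_i)$ be a probability density which is positive on the closed unit ball, and let $\varphi_i'$ be its dilate by $2$. Take $\psi^{(m)}=\bigotimes_i(\varphi_i-\varphi'_i)$, and let $\mu$ be the image of $\bigotimes_i\varphi_i$ under $\gamma$. Then
\[
\sum_{m\le l\le m+c-1}\sigma_l=\sum_{E\subset\{1,\dots,k\}}(-1)^{\#E}\mu_{m+c1_E}.
\]
For each $i$ we have $\pi_i\gamma(t)\ne\gamma(t)$ almost everywhere. So the measures with $E\neq\emptyset$ escape to infinity as $c\to\infty$, and $|f|\star\mu_m\le T^*|f|$.
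\end{proof}

Let $I\subset\{1,\dots,k\}$ be nonempty, with complement $B$. Let $\Psi$, $\Theta$, $\phi$ belong to the pure group $L=L_I$, and let $\Psi^G$ belong to $G$. We identify $\Z^I$ with $\{m\in\Z^k:m_B=0\}$. For such $m$,
\begin{equation}\label{fibre}
\sigma_m=\int\sigma^t_m\star\Delta_{\gamma(t,0)}\,dt,
\end{equation}
where $\sigma_m^t$ is the image of $\psi^{(m)}(t,z)\,dz$ under $z\mapsto\delta_m\gamma_I(t,z)$. The variable $t$ ranges over a fixed ball in $\prod_{i\in B}V_i$, and is absent if $B=\emptyset$. Applying $\pi_i$, $i\in I$, to $\gamma_I$ amounts to setting $z_i=0$. Hence $\sigma^t_m$ is a cancellative measure on $L$. In the same way $\sigma_m$ is cancellative on $G$.

\begin{lemma}\label{ltwo}
There is an $\e>0$ such that, for all $n\in\Z^I$ and all $h_m\in L^2(G)$, $m\in\Z^I$,
\[
\int\N_L\big((h_m\star\Theta_{m+n}\star\sigma_m^t)_m\big)^2dt+\N_G\big((h_m\star\Theta_{m+n}\star\sigma_m)_m\big)^2\le C2^{-2\e|n|}\sum_m\|h_m\|_2^2.
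\]
In the second term the family is extended by zero to $\Z^k$.
\end{lemma}

\begin{proof}
Both sides are sums over $m$, so we may consider a single $m$ and, after a dilation, assume that $m=0$. The measure $\omega=\int\sigma_0^t\star\widetilde{\sigma_0^t}\,dt$ is a cancellative polynomial measure on $L$. It is given by the map $\gamma_I(t,z)\gamma_I(t,z')^{-1}$, so it is full. By \eqref{two},
\begin{equation}\label{average}
\int\|h\star\Theta_n\star\sigma^t_0\|_2^2\,dt=\langle h\star\Theta_n\star\omega,h\star\Theta_n\rangle\le C2^{-\e|n|}\|h\|_2^2.
\end{equation}
For each $t$, the function $(\Theta_n\star\sigma_0^t)_{-|n|}$ is cancellative, is supported in a fixed ball, and has $C^1$ norm at most $C2^{C|n|}$. So \eqref{two} also gives
\[
\|\Theta_n\star\sigma^t_0\star\Psi_{n'}\|\le C2^{C|n|-\e|n'|},\qquad n'\in\Z^I.
\]
Take a geometric mean of the two bounds which puts little weight on the second. With a smaller $\e$,
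\[
\int\|h\star\Theta_n\star\sigma^t_0\star\Psi_{n'}\|_2^2\,dt\le C2^{-2\e(|n|+|n'|)}\|h\|_2^2.
\]
This settles the first term. By \eqref{fibre} and \eqref{average}, $\|\Theta_n\star\sigma_0\|$ decays exponentially in $|n|$. By \eqref{two} on $G$, $\|\sigma_0\star\Psi^G_{n'}\|$ decays exponentially in $|n'|$, $n'\in\Z^k$. Their geometric mean settles the second term.
\end{proof}

Take $I=\{1,\dots,k\}$ and $h_m=f\star\Psi_{m+n}$. From \eqref{unity}, Proposition \ref{partial}, and \eqref{weighted} with $u=1$, we get
\begin{equation}\label{Ttwo}
\|T^*f\|_2\le C\|f\|_2.
\end{equation}

Let $\Phi_b(x)=x^2$ for $0\le x\le1$, and $\Phi_b(x)=x(1+\log x)^b$ for $x>1$.

\begin{proposition}\label{improve}
Suppose that \eqref{crude} holds with $b=\#I$ for each group $L_I$ with $\#I<k$. Suppose that it holds for $G$ with certain $A\ge1$ and $b\in[k,\dim G]$. Let $b'=(b+k)/2$. Then
\begin{gather}
\int(T^*f-2)_+\le CA^{1/2}\int\Phi_{b'}(|f|),\label{impmod}\\
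\|T^*f\|_p^p\le CA^{1/2}(p-1)^{-b'}\|f\|_p^p,\qquad1<p\le3/2,\label{implp}
\end{gather}
where $C$ depends neither on $A$ nor on $b$.
\end{proposition}

\begin{proof}
Let $I\subset\{1,\dots,k\}$ have $s$ elements and complement $B$. An \emph{$I$-slice} is a set $\{m\in\Z^k:m_B=a\}$. Put $D_s=N^s$ for $s<k$, and $D_k=A^{1/2}N^{b'}$. We claim that, for every integrable $f$ with $|f|\le2^N$, on every $I$-slice there is a decomposition
\begin{equation}\label{claim}
f\star\sigma_m=F_m+H_m,\qquad\|F^*\|_1\le CD_s\|f\|_1,\qquad\N_G(H)^2\le CN^s\|f\|_1,
\end{equation}
the families being extended by zero outside the slice.

We use induction on $s$. For $s=0$ the slice is a point, and we take $H=0$. Let $s\ge1$. A dilation multiplies $\|F^*\|_1$, $\N_G(H)^2$ and $\|f\|_1$ by the same factor, so we may assume that the slice is $\Z^I$. Apply Corollary \ref{good} on $L=L_I$, with $\eta$ equal to the $\e$ of Lemma \ref{ltwo}. It is enough to decompose $(f1_\Omega)\star\sigma_m$ with the bounds \eqref{claim}. For we can then repeat the construction with $f1_{G\setminus\Omega}$, and so on, and sum geometric series.

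By the inclusion-exclusion formula,
\[
f1_\Omega=f1_\Omega\chi_m-\sum_{\emptyset\ne I'\subset I}(-1)^{\#I'}f_{I',m},\qquad f_{I',m}=f1_\Omega\prod_{i\in I'}1_{E_{i,m_i}}.
\]
The function $f_{I',m}$ depends only on $m_{I'}$, so it is one and the same function throughout an $(I\setminus I')$-slice. Moreover,
\[
\sum_{m_{I'}}\|f_{I',m}\|_1\le(CN)^{\#I'}\|f\|_1.
\]
We apply the induction hypothesis on each of these slices. Over disjoint slices $F^*$ is subadditive and $\N_G^2$ is additive. Hence the terms with $I'\ne\emptyset$ obey \eqref{claim}.

By \eqref{unity}, the remaining term is
\[
(f1_\Omega\chi_m)\star\sigma_m=\sum_{n\in\Z^I}h_{m,n}\star\Theta_{m+n}\star\sigma_m,\qquad h_{m,n}=(f1_\Omega\chi_m)\star\Psi_{m+n}.
\]
Let $W_{m,n}=|f|\star\phi_{m+|n|+c_0}$. Let $h^0_{m,n}$ be the restriction of $h_{m,n}$ to $\{W_{m,n}\le1\}$, and let $h^j_{m,n}$, $j\ge1$, be its restriction to $\{2^{j-1}<W_{m,n}\le2^j\}$. Corollary \ref{good} says that
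\begin{equation}\label{levels}
\sum_{j\ge0}2^{-j}\sum_m\|h^j_{m,n}\|_2^2\le C2^{\e|n|}N^s\|f\|_1.
\end{equation}
Let $H_m$ be the contribution of $j=0$, and $F_m$ that of all $j\ge1$. By Lemma \ref{ltwo} and \eqref{levels},
\[
\N_G(H)\le C\sum_n2^{-\e|n|/2}(N^s\|f\|_1)^{1/2},
\]
as required. By \eqref{fibre},
\[
\|F^*\|_1\le\sum_n\sum_{j\ge1}\int\|U_{j,n}^t\|_1\,dt,\qquad U^t_{j,n}=\sup_R\Big|\sum_{m\in R}h^j_{m,n}\star\Theta_{m+n}\star\sigma_m^t\Big|.
\]
For some fixed $c$, the kernel $\Theta_{m+n}\star\sigma^t_m$ is supported in $\delta_{m+|n|+c}\Ball\subset L$. So if $U^t_{j,n}(x)\neq0$, then $W_{m,n}(xy^{-1})>2^{j-1}$ for some $m$ and some $y$ in that set. It follows that $U^t_{j,n}$ vanishes outside
\[
O_j=\{\M_Lf>c_12^j\},
\]
where $c_1>0$ is independent of $j$, $n$ and $t$. Proposition \ref{partial} and Lemma \ref{ltwo} now give
\[
\int\|U^t_{j,n}\|_1\,dt\le C2^{-\e|n|}|O_j|^{1/2}\Big(\sum_m\|h^j_{m,n}\|_2^2\Big)^{1/2}.
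\]
We sum over $j$ by the Cauchy-Schwarz inequality and \eqref{levels}, and then over $n$:
\[
\|F^*\|_1\le C\Big(\sum_{j\ge1}2^j|O_j|\Big)^{1/2}(N^s\|f\|_1)^{1/2}.
\]
With $p=1+1/N$ we have $\sum_{j\ge1}2^j|O_j|\le C\|\M_Lf\|_p^p$ and $\|f\|_p^p\le2\|f\|_1$. By hypothesis the sum is therefore at most $CN^s\|f\|_1$ if $s<k$, and at most $CAN^b\|f\|_1$ if $s=k$. The claim is proved.

Since $(x+y-1)_+\le x+y^2$ for $x,y\ge0$, the case $s=k$ of \eqref{claim} yields
\begin{equation}\label{bounded}
\int(T^*f-1)_+\le CA^{1/2}N^{b'}\|f\|_1,\qquad|f|\le2^N.
\end{equation}
For a general $f$, let $f_0$ be its restriction to $\{|f|\le1\}$, and $f_j$, $j\ge1$, its restriction to $\{2^{j-1}<|f|\le2^j\}$. Then
\[
(T^*f-2)_+\le(T^*f_0)^2+\sum_{j\ge1}2^{-j}\big(T^*(2^jf_j)-1\big)_+.
\]
Using \eqref{Ttwo}, and \eqref{bounded} with $N=2j$, we get \eqref{impmod}. Finally, apply \eqref{impmod} to $f/\lambda$, multiply by $p(p-1)\lambda^{p-1}$, and integrate over $\lambda>0$. The left-hand side becomes $2^{1-p}\|T^*f\|_p^p$. As
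\[
p(p-1)\int_0^\infty\Phi_{b'}(x)x^{-p-1}dx\le C(p-1)^{-b'},\qquad1<p\le3/2,
\]
we obtain \eqref{implp}.
\end{proof}

\begin{theorem}\label{radon}
Let $\gamma$ be an admissible map with $k$ parameters, and let $S$ be either $T^*$ or $M_\gamma$. Then, for all $\lambda>0$ and $1<p\le2$,
\begin{equation}\label{both}
\int(Sf-\lambda)_+\le C\int|f|\log^k\Big(e+\frac{|f|}\lambda\Big),\qquad\|Sf\|_p\le\frac C{(p-1)^k}\|f\|_p.
\end{equation}
\end{theorem}

\begin{proof}
We first show, by induction on $k$, that every pure group $G$ with $k$ parameters satisfies \eqref{crude} with $b=k$. Let $\gamma_0$ be the map of Proposition \ref{examples} iii) formed from the sequence of Corollary \ref{word}. Then $\M_G\le CM_{\gamma_0}$. Suppose that \eqref{crude} holds for $G$ with the pair $(A,b)$. By Lemma \ref{dominate}, the induction hypothesis, and \eqref{implp} for $\gamma_0$, it also holds with the pair
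\[
\big(CA^{1/2},(b+k)/2\big),
\]
where $C\ge1$ is fixed. Start from $b=\dim G$ and iterate. The constants converge to $C^2$ and the exponents to $k$, which completes the induction.

Now Proposition \ref{improve} applies to $\gamma$ with $b=b'=k$. By homogeneity, \eqref{impmod} gives the first inequality for $T^*$. The second follows from \eqref{implp} and, for $3/2<p\le2$, from \eqref{Ttwo} by interpolation. The case of $M_\gamma$ follows by Lemma \ref{dominate} and monotone convergence.
\end{proof}

\section{Product kernels and the strong maximal function}

From now on $G$ is an arbitrary simply connected nilpotent Lie group, with no grading. Let $V_1,\dots,V_k$ be linearly independent nonzero subspaces of $\Ge$. Each is equipped with dilations as in Section 2, and these need not come from automorphisms of $G$. By Nagel-Ricci-Stein \cite[Section 2.2]{nrs}, every product kernel on $V=V_1\oplus\dots\oplus V_k$ can be written, in the sense of distributions, as
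\[
K=\sum_{m\in\Z^k}(\psi^{(m)})_m,
\]
where the $\psi^{(m)}$ are supported in a fixed ball and satisfy \eqref{bumps}. This is all we use. Flag kernels are a special case. We regard $K$ as a distribution on $G$ carried by $V$, and put
\[
T_K^*f=\sup_R\Big|\sum_{m\in R}f\star(\psi^{(m)})_m\Big|.
\]
Let $M_Vf(x)$ be the supremum of the means of $|f(x\exp(t_1+\dots+t_k))|$ over the products of dilates of the unit balls of the $V_i$.

\begin{theorem}\label{mainker}
The operators $T_K^*$ and $M_V$ satisfy \eqref{both}. Convolution with $K$, defined initially on $C_c^\infty(G)$, satisfies \eqref{modular} and \eqref{growth}. The constants depend on $G$ only through its step.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the free nilpotent group generated by $V$, of the same step as $G$. Let $\theta:\mathcal F\to G$ be the homomorphism which is the identity on $V$. By Proposition \ref{examples} ii) and Theorem \ref{radon}, the inequalities \eqref{both} hold on $\mathcal F$.

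They are transferred to $G$ in the usual way. Retain finitely many $m$, so that all the kernels are supported in a compact set $X\subset\mathcal F$. Apply the inequalities, the second raised to the power $p$, to the functions
\[
g\mapsto f(x\theta(g))1_{UX^{-1}}(g),
\]
restrict the left-hand sides to $U$, and integrate over $x\in G$. This gives the same inequalities on $G$ with the additional factor $|UX^{-1}|/|U|$. For $U=\delta_c\Ball$ the factor tends to $1$ as $c\to\infty$.

For a test function $f$ we have $|f\star K|\le T^*_Kf$. This gives \eqref{modular}, and \eqref{growth} for $p\le2$. The adjoint kernel $\overline{K(-t)}$ is of the same form, so the case $p>2$ follows by duality.
\end{proof}

\begin{remark}
Let $P(t)=\sum_{\beta\ne0}t^\beta X_\beta$ be any nonzero polynomial map from $\R^d$ into $G$. It lifts to a free nilpotent group with one generator of weight $|\beta|$ for each $X_\beta$. By Proposition \ref{examples} i) and the same transference, the one-parameter maximal and maximal singular Radon transforms along $P$ satisfy \eqref{both} with $k=1$.
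\end{remark}

We come to the inequality announced at the beginning.

\begin{theorem}\label{mainmax}
Let $G$ be a simply connected nilpotent Lie group of dimension $n$, and let $X_1,\dots,X_n$ be any basis of $\Ge$. The strong maximal function \eqref{strong} satisfies \eqref{jmz} with a constant depending only on $n$. Consequently, if $|f|\log^{n-1}(e+|f|)$ is locally integrable, then
\[
\lim_{\max r_j\to0}\frac1{2^nr_1\cdots r_n}\int_{|t_j|\le r_j}f\Big(x\exp\sum_jt_jX_j\Big)\,dt=f(x)\quad\text{a.e.}
\]
\end{theorem}

\begin{proof}
We may assume that $n\ge2$. Let $Z=\sum z_iX_i$ be a nonzero central vector, and let $M_Z$ be the Hardy-Littlewood maximal operator along $Z$. Given a rectangle $\{|t_i|\le r_i\}$, choose $j$ for which $|z_j|/r_j$ is the largest. In the identity
\[
\sum_it_iX_i=\frac{t_j}{z_j}Z+\sum_{i\ne j}\Big(t_i-\frac{z_i}{z_j}t_j\Big)X_i
\]
the coefficient of $X_i$ on the right is at most $2r_i$ in absolute value. So the rectangle lies in a rectangle for the basis $\{Z\}\cup\{X_i:i\ne j\}$ whose volume is $2^{n-1}$ times as large. Since $Z$ is central,
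\[
{\bf M}f\le2^{n-1}\max_jM_Z(M_jf),
\]
where $M_j$ is the operator $M_V$ for the $n-1$ lines $\R X_i$, $i\ne j$. By the weak type $(1,1)$ of $M_Z$ and Theorem \ref{mainker},
\[
|\{M_Z(M_jf)>2\lambda\}|\le\frac C\lambda\int(M_jf-\lambda)_+\le C_n\int\frac{|f|}\lambda\log^{n-1}\Big(e+\frac{|f|}\lambda\Big).
\]
This proves \eqref{jmz}. The differentiation theorem follows by localization and approximation by continuous functions in $L\log^{n-1}L$.
\end{proof}

\begin{remark}
The strong maximal function used in \cite{glowacki} has one parameter for each of the $d$ layers of a homogeneous group. The last layer is central, so the same argument shows that this operator is of weak type $L\log^{d-1}L$.
\end{remark}

\begin{remark}
The exponents are sharp on every $G$. Take ordinary scalar dilations on the $V_i$, and let $K$ be a product of Riesz kernels. Let $G_\e$ be the group with the bracket $\e[\cdot,\cdot]$. The map $x\mapsto\e x$ is an isomorphism of $G_\e$ onto $G$ which preserves $K$ and the families of rectangles and of products of balls. As $\e\to0$, the multiplication of $G_\e$ tends to addition. By Fatou's lemma, each of our estimates on $G$ thus implies the same estimate on $\R^n$, and so would any improvement of it. On $\R^n$, tensor products of one-parameter examples show that the exponent $n-1$ in \eqref{jmz} and the exponent $k$ in \eqref{modular}, \eqref{growth} and \eqref{both} cannot be lowered. We make no claim about the weak type $L\log^{k-1}L$ of $T_K^*$.
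\end{remark}

\end{document}
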